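\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newcommand{\e}{\varepsilon}
\newcommand{\R}{{\mathbb R}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cV}{{\mathcal V}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\sK}{{\mathsf K}}
\newcommand{\sG}{{\mathsf G}}
\newcommand{\sP}{{\mathsf P}}
\newcommand{\sA}{{\mathsf A}}
\newcommand{\sH}{{\mathsf H}}
\newcommand{\ip}[1]{\langle #1\rangle}
\newcommand{\tn}[1]{|\!|\!| #1 |\!|\!|}
\newcommand{\beq}{\begin{equation}}
\newcommand{\eeq}{\end{equation}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]

\begin{document}

\title{The lifetime of vortex loops in the abelian Higgs model}
\author{Claude}
\date{Autonomous unpublished manuscript}

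\begin{abstract}
We consider the abelian Higgs model in $\R^{1+3}$, with vortices of small width $\e$ and any coupling constant. Given a closed Nambu--Goto string that stays smooth and embedded, we construct solutions whose vortex follows the string for a time $\e^{-4+\delta}$, with $\delta>0$ arbitrary. The energy radiated during this time is less than any prescribed power of $\e$. Earlier results relating defects to timelike minimal surfaces concern bounded time intervals, and their methods stop at times of order $|\ln\e|$. The main tool is an adiabatic invariant which shows that an oscillating string does not amplify the radiation around it.
\end{abstract}
\maketitle

\section{introduction}

We show in this paper that smooth loops of cosmic string are long-lived. The field equations are those of the abelian Higgs model in $\R^{1+3}$,
\beq\label{ah}
-D^\alpha D_\alpha\Phi+\frac{\lambda}{2\e^2}(|\Phi|^2-1)\Phi=0,\qquad
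\e^2\partial^\alpha F_{\alpha\beta}+\ip{i\Phi,D_\beta\Phi}=0 .
\eeq
Here $\Phi$ is complex-valued, $D=d-iA$, $F=dA$, $\ip{u,v}=\operatorname{Re}(\bar uv)$, and the signature is $(-,+,+,+)$. The constant $\lambda>0$ is fixed and $0<\e\ll1$. For every closed timelike minimal surface $\Gamma$ free of cusps and self-intersections, we find solutions with a vortex that follows $\Gamma$ for $\e^{-4+\delta}$ periods of its motion.

Nielsen and Olesen \cite{no} proposed that vortices in \eqref{ah} move like Nambu--Goto strings, that is, along timelike minimal surfaces. Cosmologists use this law over a very large number of periods. Predictions of gravitational waves from strings assume that a loop keeps oscillating until gravity has drained its energy \cite{vs}, and this fails if the loop decays earlier into massive radiation. The matter is disputed. Simulations find very weak radiation from smooth strings \cite{ob}, emission from kinks and cusps \cite{mpsv}, and rapid decay of loops taken from networks \cite{hluu}; see \cite{bp} for a comparison with the Nambu--Goto law.

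\subsection{mathematical background}

Jerrard \cite{j} proved that interfaces and vortices in $\Box u+\e^{-2}f(u)=0$ follow a given smooth timelike minimal surface, for suitable data. For interfaces the description was sharpened by El Smaily and Jerrard \cite{ej}, and carried to all orders in $\e$ by del Pino, Jerrard and Musso \cite{djm}. Czubak and Jerrard \cite{cj} treated \eqref{ah}, for strings initially at rest and under a minimality hypothesis on the planar vortex which they verified for certain ranges of $\lambda$.

In all these papers the time interval is fixed as $\e\to0$. The proofs end with Gr\"onwall's inequality at a rate of order one. Even for a periodic surface they lose a fixed factor in each period, and so give nothing after $O(|\ln\e|)$ periods. For the ungauged vortices of \cite{j} this is also the expected lifetime, because of massless radiation \cite{vs}. For \eqref{ah}, where all radiation is massive, a much longer life is expected. We know of no earlier proof of this.

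\subsection{new results}

In its rest frame, and after scaling, the worldsheet $\Gamma$ of a closed Nambu--Goto string is the image of
\[
X_0(\tau,\sigma)=\Big(\tau,\ \tfrac12\big(\mathbf a(\sigma+\tau)+\mathbf b(\sigma-\tau)\big)\Big),\qquad \tau\in\R,\quad\sigma\in S^1=\R/2\pi\mathbb Z,
\]
where $\mathbf a,\mathbf b:S^1\to\R^3$ have unit speed \cite{vs}. We call $\Gamma$ a \emph{regular loop} if $\mathbf a,\mathbf b$ are smooth and $X_0(\tau,\cdot)$ is an embedding for every $\tau$. A regular loop is timelike and periodic in time. The condition is open, and examples are given in Section \ref{S:ex}.

Let $f(r)e^{i\theta}$ be the Higgs field of the planar vortex of degree one, and $\mu$ its energy (Section \ref{S:vortex}). The energy-momentum tensor of $U=(\Phi,A)$ is
\[
\cT^{\alpha\beta}(U)=\ip{D^\alpha\Phi,D^\beta\Phi}+\e^2F^{\alpha\gamma}F^\beta{}_\gamma-\eta^{\alpha\beta}\mathcal L,
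\]
with $\mathcal L$ as in \eqref{lag}. We write $\cT(\Gamma)$ for $-1$ times the inverse of the induced metric on $\Gamma$, multiplied by the Minkowski area measure of $\Gamma$.

\begin{theorem}\label{T1}
Let $\lambda>0$, let $\Gamma$ be a regular loop, and fix $\delta\in(0,1)$ and $N\ge1$. For all small $\e$ there are a smooth solution $U=(\Phi,A)$ of \eqref{ah} on the slab $|x^0|\le\e^{-4+\delta}$, and a timelike surface $\Sigma_\e$ parametrized by a map $X_\e$, with the following properties. First,
\beq\label{c1}
|\partial^k(X_\e-X_0)(\tau,\sigma)|\le C_k\,\e^4(1+|\tau|)\qquad\text{for all }k\ge0 .
\eeq
Next, let $d$ be the Minkowski distance to $\Sigma_\e$ along its normals in a tube of fixed radius $r_0$, with $d=r_0$ outside the tube. Then $\Phi$ winds once around $\Sigma_\e$, and
\beq\label{c2}
\big|\,|\Phi|-f(d/\e)\,\big|\le C\e^2 .
\eeq
Finally, for $|s|\le\e^{-4+\delta}-1$,
\begin{gather}
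\int_{\{x^0=s,\ d\ge\sqrt\e\}}\cT^{00}(U)\,dx\le C\e^N,\label{c3}\\
\|\cT(U)-\mu\,\cT(\Gamma)\|_{W^{-1,1}((s-1,s+1)\times\R^3)}\le C(\e+\e^4|s|).\label{c4}
\end{gather}
The constants do not depend on $\e$ or $s$.

Moreover, there are an exponent $N'$ independent of $\e$ and a spacelike Cauchy surface $S_0$ such that the same conclusions hold for every smooth solution whose data on $S_0$ are within $\e^{N'}$ of those of $U$ in $H^3\times H^2$.
\end{theorem}

\begin{remark}
In physical units, a loop of length $\ell$ and width $w\ll\ell$ can survive for $(\ell/w)^{4-\delta}$ oscillations. Throughout this time it keeps the shape, position and phase predicted by the Nambu--Goto law.
\end{remark}

\begin{remark}
Formally, the first finite-width correction to the Nambu--Goto law has order $\e^4$ \cite{abgs}; see also \cite{abgq}. We therefore expect a typical vortex to drift away from $\Gamma$ at times of order $\e^{-4}$, perhaps while remaining a loop. We do not prove this. The theorem also says nothing about kinks, cusps, or strongly excited strings such as those proposed in \cite{hluu}.
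\end{remark}

\subsection{about the proofs}

We construct an approximate solution of arbitrarily high order, and prove that the equation linearized about it loses only a fixed power of $\e$ over the whole time interval. The nonlinear problem is then a perturbation.

\subsubsection{the approximate solution}
We expand in the width, as in \cite{abgs,djm}. Lorentz invariance forces the corrections of orders $\e,\e^2,\e^3$ to the equation of the center line to vanish with the mean curvature. In conformal coordinates that equation is an $O(\e^4)$ perturbation of the linear wave equation, which can be solved to any order for times $\e^{-4+\delta}$.

\subsubsection{an adiabatic invariant}
In a frame that moves with the string, the linearized Hamiltonian is positive up to lower order terms, and its time derivatives are bounded by the energy. This observation goes back to \cite{j,djm}. By itself it permits exponential growth. We use instead the \emph{wave action}, roughly the energy divided by the frequency, which we define by applying the Hilbert transform in time to the symplectic form. Its derivative is a commutator with a smooth kernel, and so involves only low frequencies in time. No dispersive estimates are needed, and internal modes of the vortex cause no trouble.

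The adiabatic invariance of particle number is a familiar principle \cite{parker}, and the Hilbert transform in time is a classical multiplier for parabolic equations \cite{kaplan}. Related ideas appear in bounds on Sobolev norms for time-dependent potentials \cite{bourgain} and in the long-time dynamics of point solitons \cite{bm}.

\subsubsection{low frequencies}
Because of the mass gap, a perturbation of low frequency is essentially a displacement of the string. We estimate this displacement by duality, testing the equation against variations of the approximate solution.

\subsection{some examples}\label{S:ex}

Let $\beta(v)$ and $\alpha(v)$ be the unit vectors in the directions
\[
(\cos v,\ \sin v,\ 2\cos2v)\qquad\text{and}\qquad(\cos\phi(v),\ \sin\phi(v),\ 1+2\cos2\phi(v)).
\]
Here $\phi$ is a diffeomorphism with $\phi(v+\pi)=\phi(v)+\pi$, chosen so that the third component of $\alpha$ has mean zero. Then $\alpha,\beta$ have mean zero and disjoint images. Set $\mathbf a'(v)=\alpha(nv)$ and $\mathbf b'=-\beta$. For large $n$ this is a regular loop.

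Indeed, $\partial_\sigma X_0\ne0$ because the images are disjoint. A chord spanning a parameter interval of length $l\le\pi$ equals $\frac l2(\bar\alpha-\bar\beta)$, where the bars denote averages over intervals of lengths $nl$ and $l$. If $nl\le c$, with $c$ small, the averages lie near the two disjoint curves. If $nl\ge c$ and $l\le l_0$, with $l_0$ small, then $|\bar\alpha|\le1-c'<|\bar\beta|$. If $l\ge l_0$, then $|\bar\alpha|=O(1/n)$, while the horizontal part of $\bar\beta$ is bounded away from zero.

\section{notation and assumptions}

\subsection{general notation}

Constants $c,C$ may depend on $\Gamma,\lambda,\delta$ and on the order of approximation, but never on $\e$ or on time. The letter $p_*$ denotes an \emph{absolute} exponent, which may change from line to line but does not depend on the order of approximation. We always take $\e$ small, and we set $T=2\e^{-4+\delta}$.

The Lagrangian is
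\beq\label{lag}
\mathcal L=\tfrac12\ip{D_\alpha\Phi,D^\alpha\Phi}+\tfrac{\e^2}4F_{\alpha\beta}F^{\alpha\beta}+\e^{-2}W(\Phi),\qquad W=\tfrac\lambda8(|\Phi|^2-1)^2 .
\eeq
For a perturbation $w=(\varphi,a)$ we write $U+w=(\Phi+\varphi,A+a/\e)$. Let $E(U)=(E_\Phi,E_\beta)$ be the gradient of the action for the pairing $\ip{\varphi,\varphi'}+a^\alpha a'_\alpha$, so that \eqref{ah} reads $E(U)=0$. Its linearization $L$ is symmetric, and the associated quadratic form has density
\beq\label{Q}
\ip{J_\alpha,J^\alpha}+\tfrac12(da)_{\alpha\beta}(da)^{\alpha\beta}+\tfrac2\e a^\alpha\ip{iD_\alpha\Phi,\varphi}+\e^{-2}W''(\Phi)(\varphi,\varphi),
\eeq
where $J=D\varphi-ia\Phi/\e$. The gauge modes are $\Theta\chi=(i\chi\Phi,\e\,d\chi)$. For every $U$, gauge invariance gives
\beq\label{noether}
\ip{i\Phi,E_\Phi}=\e\,\partial^\beta E_\beta,\qquad L\Theta\chi=(i\chi E_\Phi,0).
\eeq

\subsection{the planar vortex}\label{S:vortex}

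Let $z=re^{i\theta}\in\R^2$ and, in this subsection, $\e=1$. We use the following facts from Gustafson and Sigal \cite[Theorems 1, 2 and Section 3]{gs}. For every $\lambda>0$ there is a smooth static solution
\[
\Phi_*=f(r)e^{i\theta},\qquad A_*=b(r)\,d\theta,
\]
with $f'>0$ for $r>0$, and with $1-f$ and $1-b$ decaying exponentially. Let $L_*$ and $\Theta_*$ be the planar versions of $L$ and $\Theta$, and let $\dagger$ denote the adjoint. Then the operator
\[
\mathbb L_*=L_*+\Theta_*\Theta_*^\dagger
\]
annihilates the translation modes $T_i=(D_i\Phi_*,F_{*ij}dz^j)$, $i=1,2$, and satisfies $\mathbb L_*\ge c>0$ on their orthogonal complement. Also $\Theta_*^\dagger T_i=0$.

The operators $\mathbb L_*$ and $\Theta_*^\dagger\Theta_*=-\Delta+f^2$ are of Schr\"odinger type, with positive essential spectrum. By the usual weighted estimates, their inverses preserve the Schwartz class, the first being taken on the complement of the $T_i$.

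\subsection{normal coordinates}

Let $\Sigma$ be a timelike surface parametrized by $X(\xi^0,\xi^1)$. We write $\gamma$ for its metric, $K$ for its second fundamental form, and $H=\gamma^{ab}K_{ab}$. An oriented orthonormal normal frame $\nu_1,\nu_2$, with connection form $\omega$, gives coordinates $X(\xi)+y^i\nu_i(\xi)$ near $\Sigma$. Identifying $y$ with a complex number, the Minkowski metric becomes
\beq\label{metric}
g=\gamma\big((I-y\cdot K)\,\cdot\,,(I-y\cdot K)\,\cdot\,\big)+|dy+i\omega y|^2 .
\eeq
With $y=\e z$, our first approximation is
\beq\label{U0}
U^0=\big(f(r)e^{i\theta},\ b(r)(d\theta+\omega)-\omega\big).
\eeq
Rotating the frame changes $U^0$ by a gauge transformation. Thus $U^0$ is a section of, and a connection on, the pullback of the normal bundle. We decompose $1$-forms into \emph{horizontal} and \emph{vertical} components, along $d\xi^a$ and $dy+i\omega y$ respectively.

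\section{approximate solutions}

\subsection{expansion around an arbitrary surface}

Call an expression \emph{natural of weight $j$} if it is independent of the choice of oriented orthonormal frames, and its components are universal polynomials in those of $K,\nabla K,\dots$, homogeneous of degree $j$ when $\nabla^kK$ is given degree $k+1$. The coefficients are constants or Schwartz functions of $z$.

We will count indices in a null frame $e_\pm$ of $T\Sigma$. The \emph{charge} of a component is its number of $+$ indices minus its number of $-$ indices. We use three rules.
\begin{itemize}
\item By boost invariance, a component of a natural expression involves only monomials of the same charge.
\item A monomial with $n$ factors and $m$ derivatives has weight $n+m$ and charge congruent to $m$ modulo $2$. If the expression does not depend on $z$, then $n$ has the parity of the number of free normal indices, as one sees by rotating the normal frame by $\pi$.
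\item $K_{+-}$ is a multiple of $H$, and $\nabla_\mp K_{\pm\pm}=\nabla_\pm K_{+-}$ by the Codazzi equation.
\end{itemize}

Fix a nonzero radial function $\varpi\ge0$ in $C_c^\infty(\R^2)$. For a normal vector field $c$ on $\Sigma$, put
\[
S(c)=\big(\varpi(z)(c\cdot z)\Phi,\ 0\big).
\]
This source term satisfies the first identity in \eqref{noether}. When $\Phi=\Phi_*$,
\beq\label{m0}
\int\ip{S(c),T_i}\,dz=m_0c^i,\qquad m_0=\tfrac12\int\varpi\,rff'\,dz>0 .
\eeq

\begin{lemma}\label{L1}
There are natural perturbations $w_j$ and normal fields $c_j$, of weight $j\ge1$, such that for each $J\ge5$ the sums $U^J=U^0+\sum_{j\le J}\e^jw_j$ and $c^J=\sum_{j\le J}\e^jc_j$ satisfy
\beq\label{resid}
\e^2E(U^J)=S(c^J)+O(\e^{J+1}).
\eeq
The remainder depends smoothly on finitely many derivatives of $X$, and decays rapidly in $z$ with all its derivatives. Moreover, $w_1$ is linear in $H$, and
\beq\label{cJ}
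c^J=\kappa\e\big((1+\e^2P)H+\e^4G\big).
\eeq
Here $\kappa>0$ is a constant, $P$ is a linear differential operator with natural coefficients, and $G$ is a polynomial in $\e$ with natural coefficients.
\end{lemma}

\begin{proof}
{\bf Step 1}. We expand $\e^2E(U^0+w)$ in powers of $\e$, using \eqref{metric} and \eqref{U0}. Each power of $\e$ comes with one unit of weight, if a horizontal covariant derivative of $w$ counts as one unit. Here we use that $d\omega$ is quadratic in $K$. Terms not involving $w$ decay exponentially in $z$.

At order zero, the linearization acts as $L_*$ on $\varphi$ and the vertical components of $a$, and as $-\Delta_z+f^2$ on the horizontal components.

Suppose the terms of order less than $j$ have been removed from $\e^2E-S$, and let $R_j$ be the coefficient of $\e^j$. We remove its horizontal part by inverting $-\Delta_z+f^2$. Let $R_j'$ be the rest. The leading term of \eqref{noether} gives $\Theta_*^\dagger R_j'=0$. By \eqref{m0} there is a unique $c_j$ such that $S(c_j)-R_j'$, with $S$ evaluated at $\Phi_*$, is orthogonal to $T_1,T_2$. Solve
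\[
\mathbb L_*w_j'=S(c_j)-R_j',\qquad w_j'\perp T_1,T_2 .
\]
Applying $\Theta_*^\dagger$ shows that $\Theta_*^\dagger w_j'=0$, so the same equation holds with $L_*$ in place of $\mathbb L_*$. This completes the induction. Every step is independent of the frames, so $w_j$ and $c_j$ are natural. Taylor's formula gives \eqref{resid}.

{\bf Step 2}. The first-order term comes from the volume factor $\det(I-y\cdot K)=1-\e z\cdot H+O(\e^2|z|^2)$, and is $R_1=H^iT_i$. Hence $w_1$ is linear in $H$, and $c_1=\kappa H$ with $\kappa=\|T_1\|^2/m_0$.

Each monomial in $c_j$ has charge zero and an odd number of factors, so $c_j=0$ for even $j$. A monomial in $c_3$ is either a product of three components of $K$ or a component of $\nabla^2K$. In the first case, charge zero forces a factor $K_{+-}$. In the second case it is a second derivative of $H$, by the Codazzi equation. This proves \eqref{cJ}.
\end{proof}

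From now on we multiply $1-f$, $1-b$ and the $w_j$ by a cutoff which equals $1$ for $|y|\le r_0/2$ and vanishes for $|y|\ge r_0$. The small constant $r_0$ is fixed in Section \ref{S:frame}. This changes \eqref{resid} by less than any power of $\e$. For $|y|\ge r_0$ the fields are gauge equivalent to $(1,0)$, and when the tube is embedded we extend them by this vacuum. The resulting line bundle over a slab is trivial, since the slab is contractible.

The next lemma will show that the center of mass does not drift. Define the $\R^{1+3}$-valued momentum current on $\Sigma$ by
\[
(j^a)^\beta=\int\cT^{\alpha\beta}(U^J)\,\partial_\alpha\xi^a\,\det(I-y\cdot K)\,dy .
\]

\begin{lemma}\label{L2}
We have $\nabla_aj^a=O(\e^{-1}|c^J|+\e^J)$. If $H$ and its derivatives are $O(\e^4)$, then $j^a=-\mu\gamma^{ab}\partial_bX+O(\e^4)$.
\end{lemma}

\begin{proof}
The divergence of $\cT$ is the pairing of $E$ with $(D\Phi,\e F)$. Integrating over the normal discs and using \eqref{resid} gives the first claim.

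Expand $j=\sum\e^nj_n$, with $j_n$ natural of weight $n$. The planar stress tensor of the vortex is divergence-free and so has integral zero. Hence $j_0^a=-\mu\gamma^{ab}\partial_bX$.

The tangential part of $j_n^a$ has even charge and an even number of factors. The normal part has odd charge and an odd number of factors. So $j_n=0$ for odd $n$. Modulo $H$ and $\nabla H$, the only possible components of $j_2$ are $j_2^{+-}$ and $j_2^{-+}$, and each is a universal bilinear form $B(K_{++},K_{--})$.

On any piece of minimal surface, $c^J=O(\e^5)$, and therefore $\nabla_aj_2^a=0$. For $j_2^{+-}$ this says that $B(\nabla_+K_{++},K_{--})=0$. A minimal surface is locally a sum of two arbitrary null curves, so $\nabla_+K_{++}$ and $K_{--}$ can be prescribed freely at a point. Thus $B=0$. The same argument applies to $j_2^{-+}$. Hence $j_2$ vanishes with $H$ and $\nabla H$, which proves the second claim.
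\end{proof}

\subsection{motion of the center line}

\begin{proposition}\label{P1}
Given $M\ge4$, there are $J$, $k$, and maps $X_\e$ defined for $|\tau|\le T+1$, such that $U_\e=U^J[X_\e]$ has the following properties.
\begin{enumerate}
\item The estimate \eqref{c1} holds. With all their derivatives, $H=O(\e^4)$ and $\gamma_{\tau\sigma},\ \gamma_{\tau\tau}+\gamma_{\sigma\sigma}=O(\e^M)$.
\item $E(U_\e)$ is supported in $|y|\le r_0$, and $|D^jE(U_\e)|\le C\e^M$ for $j\le3$.
\item Let $\mathbf g$ be a smooth normal field supported in $|\tau-t_0|<2$, where $2\le t_0\le T-2$. Then there is a perturbation $\psi$, supported in $\{|y|\le r_0,\ \tau\le t_0+2\}$, such that
\[
|\psi|+|D\psi|\le C\e^{-p_*}\|\mathbf g\|_{C^k},\qquad|L\psi-S(\mathbf g)|\le C\e^M\|\mathbf g\|_{C^k}.
\]
\end{enumerate}
\end{proposition}

\begin{proof}
Take $J$ and $M'$ much larger than $M$. In this proof, a quantity is \emph{negligible} if it is $O(\e^{M'})$ together with as many derivatives as we use.

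{\bf Step 1}. Let $\partial_\pm=\partial_\tau\pm\partial_\sigma$ and $R=\sum_{n\le J}(-\e^2P)^n$. For $X$ with first derivatives near those of $X_0$, set
\[
\cF(X,\mathbf g)=\partial_+\partial_-X+|\partial_\sigma X|^2\,R\,(\mathbf g^\perp-\e^4G).
\]
Here $R$, $G$ and the normal projection $\perp$ are those of $X$. The second term is normal to the surface, and it depends on $X$ only through derivatives of order at least one. In particular,
\beq\label{vir}
\partial_\mp(\partial_\pm X)^2=2\,\partial_\pm X\cdot\cF .
\eeq
If $(\partial_\pm X)^2=0$, the parametrization is conformal and $H=-|\partial_\sigma X|^{-2}\partial_+\partial_-X$. Using \eqref{cJ}, we conclude that in general
\beq\label{cg}
c^J[X]-\kappa\e\,\mathbf g^\perp=O(\e^{2J})+\big(\text{a linear differential expression in }\cF,\ (\partial_\pm X)^2\big).
\eeq
The coefficients, and the term $O(\e^{2J})$, depend smoothly on derivatives of $X$ and on $\mathbf g$ and its derivatives.

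{\bf Step 2}. Starting from $X^{(0)}=X_0$, solve
\[
\partial_+\partial_-X^{(n+1)}=\e^4\big(|\partial_\sigma X|^2RG\big)[X^{(n)}]
\]
with the Cauchy data of $X_0$ at $\tau=0$. Let $[Y]_l$ be the supremum of the derivatives of $Y$ of orders $1$ to $l$. By d'Alembert's formula,
\[
[X^{(1)}-X_0]_l\le C\e^4T,\qquad[X^{(n+1)}-X^{(n)}]_l\le C\e^4T\,[X^{(n)}-X^{(n-1)}]_{l+l_0},
\]
where $l_0$ depends only on $J$. Since $\e^4T=2\e^\delta$, finitely many iterations give a map $X_\e$ for which $\cF(X_\e,0)$ is as small a power of $\e$ as we wish. By \eqref{vir} and \eqref{cg}, we may assume that $(\partial_\pm X_\e)^2$ and $c^J$ are negligible. Also $H=O(\e^4)$, and d'Alembert's formula gives \eqref{c1} for derivatives of order at least one.

By Lemma \ref{L2}, the flux of $j$ through the circle $\{\tau=\text{const}\}$ is constant up to $O(\e^4)$, and it equals $\mu\int\partial_\tau X_\e\,d\sigma+O(\e^4)$. Hence
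\[
\frac d{d\tau}\int(X_\e-X_0)\,d\sigma=O(\e^4).
\]
This gives \eqref{c1} for the undifferentiated map. In particular, $\Sigma_\e$ has an embedded tubular neighborhood of fixed radius. Assertion (2) follows from \eqref{resid}.

{\bf Step 3}. The derivative of $\cF(X_\e+\eta Y,\eta\mathbf g)$ at $\eta=0$ is
\[
\partial_+\partial_-Y+\e^4\mathcal BY+|\partial_\sigma X_\e|^2R\,\mathbf g ,
\]
where $\mathcal B$ is a differential operator with bounded coefficients and no term of order zero. We iterate as in Step 2, now backwards from $\tau=t_0+2$ with zero data. This gives $Y$, vanishing for $\tau\ge t_0+2$, which makes the above expression negligible relative to $\|\mathbf g\|_{C^k}$, for a suitable $k$. The derivatives of $Y$ that we need are bounded by $C\|\mathbf g\|_{C^k}$, and $|Y|\le CT\|\mathbf g\|_{C^k}$. Differentiating \eqref{vir} and \eqref{cg} in $\eta$, we find that
\[
\partial_\eta c^J[X_\e+\eta Y]\big|_{\eta=0}=\kappa\e\,\mathbf g
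\]
up to an error that is negligible in the same sense.

Now differentiate $U^J[X_\e+\eta Y]$ at $\eta=0$ and fixed $x$, using normal frames that vary smoothly with $\eta$. For $|y|\ge r_0$ the result is the gauge mode $\Theta(\partial_\eta\theta)$. We subtract $\Theta(\chi\,\partial_\eta\theta)$, where $\chi$ vanishes near $\Sigma_\e$ and equals $1$ for $|y|\ge r_0$, and call the difference $\kappa\e^{-1}\psi$. Assertion (3) follows from the derivative of \eqref{resid}, from \eqref{noether}, and from the fact that $c^J[X_\e]$ is negligible.
\end{proof}

\section{an adiabatic invariant}\label{S:ad}

This section is abstract. Let $\cV\subset\cH$ be real Hilbert spaces. For $0\le t\le T_*$, let $\sK_t,\sG_t,\sP_t$ be bilinear forms on $\cH\times\cH$, $\cH\times\cV$ and $\cV\times\cV$ respectively, with $\sK_t$ and $\sP_t$ symmetric. We assume that for some $C_0$,
\[
|v|_t^2=\sK_t(v,v)\qquad\text{and}\qquad\|v\|_t^2=\sP_t(v,v)+C_0\sK_t(v,v)\ \ge\ |v|_t^2
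\]
define the topologies of $\cH$ and $\cV$. We also assume that for all $k\ge0$,
\beq\label{hyp}
\begin{gathered}
|\partial_t^k\sK_t(u,v)|\le C_k|u|_t|v|_t,\qquad|\partial_t^k\sG_t(u,v)|\le C_k|u|_t\|v\|_t,\\
|\partial_t^k\sP_t(u,v)|\le C_k\|u\|_t\|v\|_t .
\end{gathered}
\eeq
The norms at nearby times are then uniformly equivalent. We make no comparison between distant times.

The Lagrangian $-\sK(\dot q,\dot q)+2\sG(\dot q,q)+\sP(q,q)$, with a force $\ell(t)\in\cH^*$, leads to the equation
\beq\label{abs}
\dot p+\sG(\dot q,\cdot)+\sP(q,\cdot)=\ell,\qquad p=\sK(\dot q,\cdot)-\sG(\cdot,q)\in\cH^* .
\eeq

Fix $\rho\in C_c^\infty(-2,2)$ with $\rho=1$ on $[-1,1]$, and put $\rho_t(s)=\rho(s-t)$. For a function of time supported near $t$, we write $H^m(\cH)$, $H^m(\cV)$ and so on for Sobolev norms in the time variable, with values measured in the norms at time $t$. By \eqref{hyp}, the operators defined by our forms and their inverses, where these exist with uniform bounds, act boundedly on all these spaces.

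\begin{proposition}\label{P2}
Let $T_*\le2\e^{-4}$ and $M>4$. Let $q\in C^2([0,T_*];\cV)$ solve \eqref{abs}, with
\[
\|q\|_t+\|\dot q\|_t+\|\ddot q\|_t\le1,\qquad\|q(0)\|_0+|\dot q(0)|_0+|\ell(t)|_t\le\e^M .
\]
Suppose there are $\vartheta>0$ and $m_0<0$ such that
\beq\label{obs}
\|\rho_tq\|_{H^m(\cH)}\le C_m\big(\e^\vartheta\|\rho_tq\|_{H^m(\cV)}+\e^M\big)\qquad\text{for }m\le m_0,\quad3\le t\le T_*-2 .
\eeq
Then $\|q\|_t+|\dot q|_t\le C\e^{(M-4)/6}$ on $[0,T_*]$. The constant depends only on $M,\vartheta,m_0$ and the constants in the hypotheses.
\end{proposition}

\begin{proof}
{\bf Step 1}. Let $Z=(q,p)\in\cE=\cV\times\cH^*$, and define
\begin{align*}
\Omega(Z,Z')&=p'(q)-p(q'),\\
\sA_t(Z,Z)&=|p+\sG_t(\cdot,q)|_t^2+\sP_t(q,q).
\end{align*}
The form $\Omega$ does not depend on $t$. The symmetric form $\sA_t$ and its time derivatives are bounded on $\cE$, and $\sA_t+C_0\sK_t(q,q)$ is coercive. Equation \eqref{abs} says that
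\beq\label{ham}
\Omega(\dot Z,Z')=\sA_t(Z,Z')-\ell(q')\qquad\text{for all }Z'\in\cE .
\eeq
Testing \eqref{abs} with $\dot q$ and using Gr\"onwall's inequality gives the usual energy estimate
\beq\label{gron}
\|Z(t)\|\le Ce^{C|t-t'|}\big(\|Z(t')\|+\e^M\big).
\eeq
We will use it only for bounded $|t-t'|$. For $r\ge3$, put
\[
a_m(r)=\sup_{r\le t\le T_*-r}\|\rho_tZ\|_{H^m(\cE)} .
\]
We have $a_1(r)\le C$. Only finitely many values of $r$ will occur, so by \eqref{gron} we may assume that these ranges of $t$ are nonempty. If $r+2\le t\le T_*-r-2$, a partition of unity gives $\|\rho_t'Z\|_{H^m(\cE)}\le Ca_m(r)$. A similar remark applies to $\rho_t'q$ in $H^m(\cH)$.

{\bf Step 2}. Fix $m<0$. Write $\zeta=\rho_tZ$ and $\mathsf Y=(\Lambda^2-\partial_s^2)^{m/2}$, where $\Lambda$ is a large constant. Extend the coercive form $\sA_s+C_0\sK_s$ from the support of $\rho_t$ to all $s\in\R$, keeping its bounds and making it constant for $|s-t|\ge2$. Its commutator with $\mathsf Y$, composed with $\mathsf Y^{-1}$, has norm $O(1/\Lambda)$ on $L^2(\cE)$. So if $\Lambda$ is large enough, depending on $m$, then
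\[
\int\sA_s(\zeta,\mathsf Y^2\zeta)\,ds\ge c\|\zeta\|_{H^m(\cE)}^2-C\|\rho_tq\|^2_{H^m(\cH)} .
\]
Multiply \eqref{ham} by $\rho_t$ and take $Z'=\mathsf Y^2\zeta$. This yields
\beq\label{gard}
c\|\zeta\|_{H^m(\cE)}^2\le\Big|\int\Omega(\dot\zeta,\mathsf Y^2\zeta)\,ds\Big|+\Big|\int\Omega(\rho_t'Z,\mathsf Y^2\zeta)\,ds\Big|+C\|\rho_tq\|^2_{H^m(\cH)}+C\e^M .
\eeq

{\bf Step 3}. We show that the low frequencies are small. The form $\Omega$ involves $q$ only through its norm in $\cH$. So each of the first three terms on the right of \eqref{gard} is bounded by a local $H^m(\cE)$ norm of $Z$ times a local $H^{m+1}(\cH)$ norm of $q$. For $m+1\le m_0$, hypothesis \eqref{obs} then gives
\[
a_m(r+2)^2\le Ca_m(r)\big(\e^\vartheta a_{m+1}(r)+\e^M\big)+C\e^M .
\]
Since $a_m\le a_{m+1}\le C$, it follows that
\[
a_m(r+2)\le C\e^{\vartheta/2}a_{m+1}(r)+C\e^{M/2}.
\]
After finitely many iterations we find $m_1<-1$ and $r_1$ such that
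\beq\label{low}
a_{m_1}(r_1)\le C\e^{M/2}.
\eeq

{\bf Step 4}. Let $\sH$ be the Fourier multiplier in time with symbol $i\operatorname{sgn}$. Its kernel is $-1/\pi(s-s')$. Define the wave action
\[
I(t)=\int\Omega(\sH\zeta,\zeta)\,ds,\qquad\zeta=\rho_tZ .
\]
The bilinear form on the right is symmetric and invariant under translations of $s$. Since $\partial_t\zeta=-\partial_s\zeta+\rho_t\dot Z$, we get
\[
I'(t)=-2\int\Omega(\rho_t\dot Z,\sH\zeta)\,ds=-2\int\sA_s(\zeta,\sH\zeta)\,ds+O(\e^M).
\]
By the symmetry of $\sA_s$, this is
\beq\label{key}
I'(t)=\frac1\pi\iint\frac{\sA_s-\sA_{s'}}{s-s'}\big(\zeta(s),\zeta(s')\big)\,ds\,ds'+O(\e^M).
\eeq
By \eqref{hyp}, the kernel in \eqref{key} is smooth in $(s,s')$, with uniform bounds on the support of $\zeta(s)\zeta(s')$. The double integral is therefore at most $C\|\zeta\|^2_{H^{m_1}(\cE)}$, which is $O(\e^M)$ by \eqref{low}. Also $|I(r_1)|\le C\e^{2M}$ by \eqref{gron}. Hence
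\beq\label{I}
|I(t)|\le C\e^{M-4}\qquad\text{for }r_1\le t\le T_*-r_1 .
\eeq

{\bf Step 5}. Now take $m=-1/2$ in \eqref{gard}. The operator $\mathsf Y^2\partial_s-\sH$ has order $-2$, so the first integral equals $I(t)+O(\|\zeta\|^2_{H^{-1}(\cE)})$. The definition of $p$ expresses $\dot q$ in terms of $Z$. It shows that local $L^2(\cH)$ norms of $q$ are bounded by local $H^{-1}(\cE)$ norms of $Z$. The next two terms in \eqref{gard} are thus at most $Ca_{-1}^2$. With $\gamma_0=\e^{(M-4)/2}$ and $r\ge r_1$, we obtain
\[
a_{-1/2}(r+2)\le C\gamma_0+Ca_{-1}(r)\le C\gamma_0+Ca_{-1/2}(r)^{1-\theta_0}\gamma_0^{\theta_0}.
\]
In the last step we interpolated with \eqref{low}; the exponent $\theta_0\in(0,1)$ depends only on $m_1$. Starting from $a_{-1/2}\le C$, finitely many iterations give $a_{-1/2}(r_2)\le C\gamma_0^{1/2}$ for some $r_2$. Interpolating with $a_1\le C$, we get $a_0(r_2)\le C\gamma_0^{1/3}$. Thus every time in $[0,T_*]$ is within bounded distance of a time at which $\|Z\|\le C\gamma_0^{1/3}$, and \eqref{gron} completes the proof.
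\end{proof}

\section{the linearized equation}

Throughout this section $(\Phi,A)=U_\e$ is given by Proposition \ref{P1}.

\subsection{a moving frame}\label{S:frame}

Near $\Sigma_\e$, extend $\tau$ to be constant on normal discs. Then $d\tau$ and $dx^0$ are timelike with the same orientation, and $\tau-x^0=O(|y|+\e^\delta)$. Define
\[
t=x^0+\chi(|y|)(\tau-x^0),
\]
where $\chi$ is supported in a small tube, equals $1$ near $0$, and has $|y|\,|\chi'(|y|)|$ uniformly small. A logarithmic cutoff will do. Then $dt$ is close to a convex combination of $d\tau$ and $dx^0$, so the level sets $S_t$ are uniformly spacelike Cauchy surfaces.

Choose normal frames that are parallel along the curves $\sigma=\text{const}$. The vector field $\partial_\tau$, taken at fixed $(\sigma,y)$, does not depend on this choice. Let $\Xi$ be the field $\chi\partial_\tau+(1-\chi)\partial_{x^0}$, normalized so that $\Xi t=1$. It is uniformly timelike. We now fix $r_0$ so that $\chi=1$ for $|y|\le2r_0$.

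We identify the slices $S_t$ by the flow of $\Xi$. We identify the fibers of the line bundle by parallel transport along this flow, for the connection of the cut-off field $U^0$. A dot denotes the resulting time derivative.

The flow may distort the slices badly over long times, but this will not matter. On any window $|t-t_0|\le2$ we use coordinates transported from $S_{t_0}$, equal to $(t,\sigma,y)$ in the tube. In these coordinates the metric and all its derivatives are bounded, uniformly in $t_0$ and $\e$. Since $\Xi$ is timelike, the spatial block of the inverse metric is positive definite.

Let $i,j$ denote normal indices. In the tube, \eqref{metric}, Lemma \ref{L1} and Proposition \ref{P1} give
\begin{gather}
\begin{gathered}
\sqrt{-g}=\sqrt{-\gamma}\,\big(1+O(|y|^2+\e^2)\big),\qquad g^{ij}=\delta^{ij}+O(|y|^2),\\
g^{\sigma i},\,g^{ti}=O(|y|),\qquad g^{t\sigma}=O(|y|+\e),
\end{gathered}\label{gest}\\
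(\Phi,\e A_i)=(\Phi_*,A_{*i})(y/\e)+O(\e^2),\qquad A_\sigma=O(1),\qquad A_t=O(\e).\label{Uest}
\end{gather}
These bounds persist under differentiation in $t$ and $\sigma$, and \eqref{Uest} also persists under $\e\nabla_y$. As in \cite{j}, it is essential that $\sqrt{-g}$ has no term of order $|y|$. This is because $H=O(\e^4)$.

\subsection{the quadratic form}

Write a perturbation as $w=(q,\e u\,dt)$, where $q$ consists of $\varphi$ and the spatial components of $a$. Let $\Theta_t\chi$ be the spatial part of $\Theta\chi$. Let $\Theta_t^\dagger$ be its adjoint, for the measure $\sqrt{-g}$ on $S_t$ and the spatial block of the inverse metric. We write $\|\cdot\|$ for $L^2$ norms on a slice. The Poincar\'e inequality on discs of radius $\e$ gives
\beq\label{theta}
c\big(\|\chi\|+\e\|\nabla\chi\|\big)\le\|\Theta_t\chi\|\le C\big(\|\chi\|+\e\|\nabla\chi\|\big).
\eeq
The upper bound also holds for the time derivatives of $\Theta_t$.

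Let $T_i^\e(y)$ be the fields $T_i(y/\e)$, cut off radially to the tube and normalized in $L^2(dy)$. On each window, decompose $q=\sum c^i(\sigma)T_i^\e+q^\perp$, where $q^\perp$ is orthogonal to the $T_i^\e$ on every normal disc. Set
\[
\tn q^2=\|c\|^2_{H^1(S^1)}+\|\nabla q^\perp\|^2+\e^{-2}\|q^\perp\|^2 .
\]

\begin{lemma}\label{L3}
With $e=\dot q-\Theta_tu$, the integral of \eqref{Q} over a slice, against $\sqrt{-g}$, has the form
\[
Q_t=-\sK^0(e,e)+2\sG^0(e,q)+2\sG^1(u,q)+\sP^0(q,q).
\]
Put $\sP^1(q,q)=\sP^0(q,q)+\e^{-2}\|\Theta_t^\dagger q\|^2$. Then, uniformly on every window,
\[
\sK^0(e,e)\ge c\|e\|^2,\qquad\sP^1(q,q)\ge c\tn q^2-C\|q\|^2 .
\]
The forms $\sK^0,\sG^0,\sG^1,\sP^1$ and all their time derivatives are uniformly bounded, when $e$ and $u$ are measured in $L^2$ and $q$ in $\tn\cdot$.
\end{lemma}

The proof is a computation, which we give in the Appendix.

\subsection{the main estimate}

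For $0<T_*\le T$, let
\[
\|w\|_k=\sup_{0\le t\le T_*}\ \sum_{j\le k}\|D^jw\|_{L^2(S_t)} .
\]
Here $D$ denotes spacetime derivatives in the standard coordinates, covariant on $\varphi$. Let $\|w\|_{k,0}$ be the same sum at $t=0$.

\begin{proposition}\label{P3}
There is an absolute exponent $M_0$ with the following property. Let $U_\e$ be given by Proposition \ref{P1} with $M\ge M_0$, and let $\e$ be small. Then every smooth $w$ with $\partial^\alpha a_\alpha=0$ and $\|w\|_3<\infty$ satisfies
\beq\label{lin}
\|w\|_3\le\e^{-M_0}\big(\|w\|_{3,0}+\|Lw\|_2\big).
\eeq
\end{proposition}

\begin{proof}
We will show that if Proposition \ref{P1} holds with a large exponent $M$, then
\beq\label{goal}
\|w\|_3\le1,\quad\|w\|_{3,0}+\|Lw\|_2\le\e^M\qquad\Longrightarrow\qquad\|w\|_3\le C\e^{M/24-p_*}.
\eeq
For $M=M_0$ large and $\e$ small, the last quantity is at most $1/2$, and \eqref{lin} follows by homogeneity. The conclusions of Proposition \ref{P1} for $M\ge M_0$ imply those for $M_0$.

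{\bf Step 1}. We change gauge. By \eqref{theta} there is a unique $\chi$ such that the spatial part of $w'=w-\Theta\chi$ is annihilated by $\Theta_t^\dagger$ at every time. Elliptic regularity gives $\|\partial_t^j\chi\|_{H^{4-j}}\le C\e^{-p_*}$ for $j\le3$, with an extra factor $\e^M$ at $t=0$. By \eqref{noether}, $\|Lw'\|_2\le C\e^{M-p_*}$.

Next we subtract a term $(0,\e u_1dt)$, so that the result $w''$ satisfies the linearized Gauss law exactly. This means that $Lw''$ is orthogonal to all perturbations of the form $(0,u'dt)$. It is an elliptic equation for $u_1$ on each slice, whose operator comes from the form $\sK^0(\Theta_t\cdot,\Theta_t\cdot)$. Hence $\|\partial_t^ju_1\|_{H^2}\le C\e^{M-p_*}$ for $j\le2$, and
\[
\|Lw''\|_0\le C\e^{M-p_*}.
\]
From now on we write $w''=(q,\e u\,dt)$. Thus $\Theta_t^\dagger q=0$. The $H^1$ norms of $q$, $u$ and their first two time derivatives are at most $C\e^{-p_*}$, and at $t=0$ they are at most $C\e^{M-p_*}$.

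{\bf Step 2}. We put the equation for $q$ in the form \eqref{abs}. As a function of $u$, the form $Q_t$ is uniformly concave, by \eqref{theta}. The Gauss law says that $u$ is its maximizer. So $u$ is a linear function of $(q,\dot q)$, with
\beq\label{ubd}
\|u\|+\e\|\nabla u\|\le C\big(\|\dot q\|+\tn q\big).
\eeq
Moreover, $q$ solves the Euler--Lagrange equation of
\[
\max_uQ_t=-\sK^\flat(\dot q,\dot q)+2\sG^\flat(\dot q,q)+\sP^\flat(q,q),
\]
with a force of size $C\e^{M-p_*}$ in $L^2$. Here
\[
\sK^\flat(v,v)=\min_u\sK^0(v-\Theta_tu,v-\Theta_tu),\qquad\sP^\flat\ge\sP^0 .
\]
The forms $\sK^\flat$, $\sG^\flat$ and $\sP^\flat-\sP^0$ inherit the bounds of Lemma \ref{L3}, with all time derivatives.

Let $\Pi_t=\Theta_t(\Theta_t^\dagger\Theta_t)^{-1}\Theta_t^\dagger$ be the orthogonal projection onto the gauge modes. It is uniformly bounded on $L^2$ with all its time derivatives, and $\sK^\flat(v,v)\ge c\|(1-\Pi_t)v\|^2$. We add to the Lagrangian the terms
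\[
\e^{-2}\|\Theta_t^\dagger q\|^2-\|\Pi_t\dot q+\dot\Pi_tq\|^2 .
\]
They are quadratic in quantities that vanish identically for our solution, so $q$ still solves the Euler--Lagrange equation. The new kinetic form $\sK$ is coercive on all of $L^2$. The new potential form is
\[
\sP=\sP^1+(\sP^\flat-\sP^0)-\|\dot\Pi_t\cdot\|^2 .
\]
By Lemma \ref{L3}, the assumptions of Section \ref{S:ad} hold with $\cH=L^2$ and $\cV=H^1$. On each window, the norms $|\cdot|_t$ and $\|\cdot\|_t$ are uniformly equivalent to $\|\cdot\|$ and $\tn\cdot$.

{\bf Step 3}. We verify \eqref{obs}. In the tube define
\[
h^i(t,\sigma)=\e^{-1}\int\varpi(z)\,z^i\ip{\Phi,\varphi}\sqrt{-g}\,dy,\qquad z=y/\e,
\]
where $\varphi$ is the first component of $q$. Let $3\le t_0\le T_*-2$, and let $\mathbf g$ and $\psi$ be as in Proposition \ref{P1}(3). Let $\eta(t)$ vanish near $0$ and equal $1$ for $t\ge1$. Since $L$ is symmetric,
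\[
\e\int\mathbf g\cdot h\,dt\,d\sigma=\int\ip{S(\mathbf g),w''}=\int\ip{\eta\psi,Lw''}-\int\ip{[L,\eta]\psi,w''}-\int\eta\,\ip{L\psi-S(\mathbf g),w''}.
\]
The commutator is supported in $0\le t\le1$, where $w''$ is $O(\e^{M-p_*})$ in $L^2$ by \eqref{gron} and \eqref{ubd}. So all three terms are bounded by $C\e^{M-p_*}\|\mathbf g\|_{C^k}$. With $k'=k+2$, it follows that
\[
\|\rho_{t_0}h\|_{H^{-k'}(\R\times S^1)}\le C\e^{M-p_*}.
\]

The map $q\mapsto h$ is bounded from $\cH$ to $L^2(S^1)$ and from $\cV$ to $H^1(S^1)$, with all its time derivatives. Let $\vartheta=\min\{1,M/2k'\}$, and split $h$ at the frequency $\e^{-\vartheta}$ in $\sigma$. For $m\le-k'$ we obtain
\[
\|\rho_{t_0}h\|_{H^m(L^2(S^1))}\le C\e^\vartheta\|\rho_{t_0}q\|_{H^m(\cV)}+C\e^{M/2-p_*}.
\]
By \eqref{m0}, \eqref{gest} and \eqref{Uest}, the field $\sum c^iT_i^\e$ is sent to $(c_*\sqrt{-\gamma}\,I+O(\e))\,c$, for a constant $c_*>0$. We can therefore recover $c$ from $h$ and $q^\perp$, by operators that are bounded with all time derivatives. Since $\|q^\perp\|\le\e\tn q$, we conclude that \eqref{obs} holds, with exponent $M/2-p_*$ in place of $M$.

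Proposition \ref{P2}, applied to $\e^{p_*}q$, and \eqref{ubd} now give
\[
\|q\|_{H^1}+\|\dot q\|+\|u\|_{H^1}\le C\e^{M/12-p_*}\qquad\text{on }[0,T_*].
\]

{\bf Step 4}. We return to the original gauge. Interpolating in time between the bounds for $u$ and $\ddot u$, and using the bound for $\dot u(0)$ when $t$ is small, we get $\|\dot u\|\le C\e^{M/24-p_*}$. Hence $\|w'\|_1\le C\e^{M/24-p_*}$.

The condition $\partial^\alpha a_\alpha=0$ says that $\e\,\partial^\alpha\partial_\alpha\chi=-\partial^\alpha a'_\alpha$. This is the flat wave equation, so its energy estimate loses only a power of $T$. Thus $\|\chi\|_1\le C\e^{M/24-p_*}$, and therefore
\[
\|w\|_0\le C\e^{M/24-p_*}.
\]

{\bf Step 5}. Finally we recover the derivatives. Because $\partial^\alpha a_\alpha=0$, the field $D^\alpha D_\alpha\varphi$ is a linear combination of $Lw$ and undifferentiated components of $w$. Likewise $\partial^\alpha\partial_\alpha a$ is a linear combination of $Lw$, $w$ and $D\varphi$. The coefficients and the curvature $F$, with the derivatives we need, are $O(\e^{-p_*})$.

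Commute these equations with $D^{k-1}$. The commutators involve at most $k-1$ derivatives of $\varphi$. The energy estimate associated with the Killing field $\partial_{x^0}$, on the slices $S_t$, then gives for $k=1,2,3$
\[
\|\varphi\|_k\le C\e^{-p_*}\big(\|w\|_{k-1}+\e^M\big),\qquad\|a\|_k\le C\e^{-p_*}\big(\|\varphi\|_k+\|w\|_{k-1}+\e^M\big).
\]
No Gr\"onwall argument is involved here: we simply integrate the right-hand sides over $[0,T_*]$. Together with Step 4, this proves \eqref{goal}.
\end{proof}

\section{Proof of Theorem \ref{T1}}

Take $N_1$ large compared with $N$, $M_0$ and the absolute exponents. Let $U_\e$ be given by Proposition \ref{P1} with $M=3N_1$. We look for $U=U_\e+w$ with $\partial^\alpha a_\alpha=0$.

{\bf Step 1}. We choose the data. Let $n$ be the unit normal to $S_0$. Take $w=0$ on $S_0$, and set
\[
\big(D_n\varphi,\ (da)(n,\cdot)\big)=\Theta_0\chi .
\]
The Gauss constraint for $U_\e+w$ becomes the equation $(|\Phi|^2-\e^2\Delta_{S_0})\chi=O(\e^M)$, where $\Phi$ is the Higgs field of $U_\e$. It is uniquely solvable by \eqref{theta}. The remaining normal derivative of $a$ is fixed by the gauge condition.

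The system
\[
E_\Phi(U_\e+w)=0,\qquad E_\beta(U_\e+w)-\partial_\beta\partial^\alpha a_\alpha=0
\]
is a semilinear wave system. It has a smooth solution for as long as $\|w\|_3$ stays finite. By \eqref{noether}, $\partial^\alpha a_\alpha$ solves the free wave equation. Its Cauchy data vanish, by the gauge condition and the Gauss constraint. So it is zero, and $U$ solves \eqref{ah}. Computing higher time derivatives from the equation, we find
\beq\label{data}
\|w\|_{3,0}\le\e^{2N_1}.
\eeq
Any data that satisfy the Gauss constraint, and lie within $\e^{N'}$ of these with $N'=3N_1$, can be put in the same gauge and also satisfy \eqref{data}. The rest of the proof applies to all such data.

{\bf Step 2}. The nonlinear part of $E(U_\e+w)$ is a polynomial in $w$ and $Dw$, of degree at least two, with coefficients $O(\e^{-p_*})$. Since $H^2(\R^3)$ is an algebra, it has norm at most $C\e^{-p_*}\|w\|_3^2$ in $\|\cdot\|_2$ when $\|w\|_3\le1$. If $\|w\|_3\le\e^{N_1}$ on $[0,T_*]$, Proposition \ref{P3} gives
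\[
\|w\|_3\le C\e^{-M_0}\big(\e^{2N_1}+\e^{M}+\e^{2N_1-p_*}\big)\le\tfrac12\e^{N_1}.
\]
By continuity, the solution exists and satisfies $\|w\|_3\le\e^{N_1}$ up to $t=T$. The same argument applies to negative times. The region $|t|\le T$ contains the slab $|x^0|\le\e^{-4+\delta}$, with room to spare.

{\bf Step 3}. Conclusion \eqref{c1} is part of Proposition \ref{P1}. By the Sobolev and trace inequalities, $w$ and $Dw$ are $O(\e^{N_1})$, both pointwise and in $L^2$ on each hyperplane $\{x^0=s\}$. It therefore suffices to check the other conclusions for $U_\e$.

The winding number and \eqref{c2} follow from \eqref{Uest}. The energy density of $U_\e$ is at most $\e^{-2}$ times a rapidly decreasing function of $d/\e$, and it vanishes outside the tube. This gives \eqref{c3}. It also shows that replacing a Lipschitz test function by its value at the center of each normal disc costs $O(\e)$. As in Lemma \ref{L2}, the integral of $\cT(U_\e)$ over a normal disc is $-\mu$ times the inverse metric of $\Sigma_\e$, up to $O(\e)$. Comparing $\Sigma_\e$ with $\Gamma$ by \eqref{c1}, we obtain \eqref{c4}. \qed

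\section{Appendix}

\begin{proof}[Proof of Lemma \ref{L3}]
The indices $k,l$ run over the three spatial coordinates, and $i,j$ over the two normal ones. In the tube put
\[
\mathfrak a=(|y|+\e)\big(|\nabla_yq|+\e^{-1}|q|\big),\qquad\mathfrak b=|\partial_\sigma q|+|\nabla_ya_\sigma|+\e^{-1}|a_\sigma| .
\]
The modes $T_i^\e$ are concentrated at scale $\e$, do not depend on $\sigma$, and have no $a_\sigma$ component. Hence
\beq\label{ab}
\|\mathfrak a\|+\|\mathfrak b\|\le C\tn q,\qquad\|\mathfrak a\|\le C(r_1+\e)\tn q+C\|q\|\quad\text{if }q=0\text{ off }\{|y|\le r_1\}.
\eeq
Away from any fixed tube, the $L^2$ norm of $|\nabla q|+\e^{-1}|q|$ is at most $C\tn q$.

{\bf Step 1}. The components of $e$ are $J_t+iA_t\varphi$ and $(da)_{tk}$. Substituting in \eqref{Q}, we find that $\sK^0$ has density
\[
-g^{tt}|e_\varphi|^2+(g^{tk}g^{tl}-g^{tt}g^{kl})e_ke_l .
\]
This is positive definite, since $g^{tt}<0$ and $(g^{kl})>0$.

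Each term of $\sG^0$ contains a factor $g^{tk}$ or $A_t$. By \eqref{gest} and \eqref{Uest}, its density in the tube is $O(|e|(\mathfrak a+\mathfrak b))$. Outside the tube it is $O(|e|(|\nabla q|+\e^{-1}|q|))$.

The density of $\sG^1$ is $u\,g^{t\alpha}\ip{iD_\alpha\Phi,\varphi}$. This is $O(|u||\varphi|)$, because $|y|\,|D_i\Phi|$ is bounded. The same estimates hold after differentiation in $t$.

{\bf Step 2}. Give each slice the Riemannian metric with inverse $(g^{kl})$, and the measure $\sqrt{-g}$. Then $\Theta_t^\dagger q=\ip{i\Phi,\varphi}-\e\operatorname{div}a$, with the divergence taken for this measure. The weighted Bochner formula is
\[
\int|da|^2+(\operatorname{div}a)^2=\int|\nabla a|^2+\operatorname{Ric}(a,a),
\]
where $\operatorname{Ric}$ is the weighted Ricci tensor, which is bounded with all its derivatives. We also integrate the term $-\frac2\e\ip{i\Phi,\varphi}\operatorname{div}a$ by parts. The density of $\sP^1$ becomes
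\beq\label{boch}
|D\varphi|^2+|\nabla a|^2+\frac4\e a^k\ip{iD_k\Phi,\varphi}+\frac1{\e^2}\Big(|\Phi|^2|a|^2+W''(\Phi)(\varphi,\varphi)+\ip{i\Phi,\varphi}^2\Big),
\eeq
plus terms containing $\operatorname{Ric}$, $A_t$ or $g^{tk}D_t\Phi$. These last terms are $O(|q|^2+\e|q||\nabla q|)$.

Let $\chi_1^2+\chi_2^2=1$, where $\chi_1=1$ for $|y|\le r_1/2$ and $\chi_1=0$ for $|y|\ge r_1$. The radius $r_1$ is small and independent of $\e$. Then
\[
\sP^1(q,q)=\sum_{n=1,2}\sP^1(\chi_nq,\chi_nq)+O(\|q\|^2),
\]
and likewise for the time derivatives of $\sP^1$. Also $\tn q$ is comparable to $\tn{\chi_1q}+\tn{\chi_2q}$. We may thus treat the two pieces separately.

On the support of $\chi_2$, the field $U_\e$ differs from a vacuum by $O(\e^2)$ and less. There \eqref{boch} is comparable to $|\nabla q|^2+\e^{-2}|q|^2$, and all the claims are clear.

{\bf Step 3}. Let $q$ be supported in $|y|\le r_1$, and put $q'=(\varphi,a_1,a_2)$. By \eqref{gest}, the Christoffel symbols of the slice are bounded, and those with three normal indices are $O(|y|)$. We insert \eqref{gest} and \eqref{Uest} in \eqref{boch}, and obtain
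\begin{align*}
\sP^1(q,q)={}&\int\sqrt{-\gamma}\ \ip{\mathbb L_\e q',q'}_{L^2(dy)}\,d\sigma\\
&+\int\sqrt{-\gamma}\,\gamma^{\sigma\sigma}\Big(|\partial_\sigma q'|^2+\gamma^{\sigma\sigma}|\partial_\sigma a_\sigma|^2+|\nabla_ya_\sigma|^2+\frac{f(|y|/\e)^2}{\e^2}a_\sigma^2\Big)\,dy\,d\sigma\\
&+\int O\big(\mathfrak a^2+\mathfrak a\mathfrak b+(|y|+\e)\mathfrak b^2\big)\,dy\,d\sigma .
\end{align*}
Here $\mathbb L_\e$ is $\e^{-2}\mathbb L_*$, written in the variable $y=\e z$. It does not depend on $t$.

By Section \ref{S:vortex}, and since $-\Delta+f^2\ge c$, the sum of the first two lines is bounded above and below by positive multiples of $\tn q^2$, up to $O(\|q\|^2)$. By \eqref{ab}, the third line is at most
\[
C(r_1+\e)\tn q^2+C\|q\|\,\tn q .
\]
Choosing $r_1$ small gives the lower bound for $\sP^1$.

In the first two lines, time derivatives fall only on $\sqrt{-\gamma}$ and $\gamma^{\sigma\sigma}$, which do not depend on $y$. The coefficients in the third line obey the same bounds after differentiation in $t$. This proves the upper bounds.
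\end{proof}

\end{document}
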